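\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,wasysym}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{Thm}{Theorem}
\newtheorem*{MainRes}{Main Result}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Def}{Definition}
\newtheorem{Exa}{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Attr}{\mathrm{Attr}}
\newcommand{\Ack}{\mathrm{Ack}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Try}{\textit{Try}}
\newcommand{\Visit}{\textit{Visit}}
\newcommand{\Locate}{\textit{Locate}}
\newcommand{\Sweep}{\textit{Sweep}}
\SetKwProg{Fn}{Procedure}{}{}
\DontPrintSemicolon

\title{Bottleneck Paths and Alternating Reachability\\ in Expected Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weighted alternating graph is a directed graph whose vertices are divided between two players and whose arcs carry weights from a totally ordered set. In bottleneck alternating reachability, Player~$\square$ must force a pebble to a target while keeping the heaviest traversed arc as light as possible. The one-player case is the directed bottleneck path problem.

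Without weights, the problem takes linear time. With weights that can only be compared, the best bound on sparse graphs with $n$ vertices and $m$ arcs has been the $O(m\log^* n)$ obtained by Gabow and Tarjan in 1988. Linear time has been open even for one player.

Our main result is a zero-error randomized algorithm that runs in $O(m)$ expected time. It comes from a general theorem: if a monotone property can be maintained under insertions in total time $M$, then the weight threshold at which it starts to hold can be found in $O(M)$ expected time. We also lower the deterministic bound to $O(m\,\alpha(m))$, where $\alpha$ is the inverse Ackermann function.

It follows that directed bottleneck paths, bottleneck spanning arborescences, Deterministic Graphical Games with a given start vertex, and weighted Update Games can all be solved in expected linear time.
\end{abstract}

\section{Introduction}
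Alternating reachability~\cite{CKS81} is the two-player form of graph reachability. Player~$\square$ and Player~$\ocircle$ each own part of the vertices, the owner of the current vertex moves a pebble along an arc, and Player~$\square$ tries to reach a target. An attractor computation finds the winner in linear time. It is natural to ask which other problems on alternating graphs are equally easy. Comin and Rizzi~\cite{CR16} gave a linear-time algorithm for \emph{Update Games}~\cite{DK00}, in which Player~$\square$ must visit every vertex infinitely often, by extending depth-first search and strongly-connected components to this setting.

These are yes/no problems. Their simplest quantitative versions put a weight on each arc, say the risk or the delay of a link, and ask for the least $\lambda$ such that Player~$\square$ can win without any arc heavier than $\lambda$ being traversed. Only the order of the weights matters, so the natural setting is the \emph{comparison model}, where weights are accessed by pairwise comparisons alone. For reachability, sorting the weights and inserting the arcs one by one takes $O(m\log m)$ time. The question is whether the weights need cost anything beyond linear time.

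This question is old even without an opponent, where it is the \emph{bottleneck path} problem. On undirected graphs Camerini~\cite{Cam78} obtained linear time by contracting connected components. On directed graphs, Gabow and Tarjan~\cite{GT88} obtained $O(m\log^* n)$ for bottleneck spanning arborescences, and the same method applies to paths. Chechik, Kaplan, Thorup, Zamir and Zwick~\cite{CKTZZ16} improved this to $O(m\,\beta(m,n))$ expected time, where $\beta(m,n)=\min\{i\ge1\mid \log^{(i)}n\le m/n\}$. On sparse graphs this is still $\Theta(m\log^* n)$.

With two players the problem has been studied in the form of \emph{Deterministic Graphical Games}~\cite{Was90}, that is, zero-sum games with payoffs at $k$ terminal vertices. Andersson, Hansen, Miltersen and S{\o}rensen~\cite{AHMS12} solved them from a given start vertex in $O(m\,\beta(m,k))$ time, and asked for a linear-time algorithm. One was claimed in~\cite{CKTZZ16}, but Gorbachev~\cite{Gor26} recently found a counterexample to it. He also showed that a linear-time algorithm for these games would give one for directed bottleneck paths, a problem he records as open since the work of Gabow and Tarjan.

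In this work we obtain expected linear time for all of these problems.

\subsection{Results and Organization}
Section~\ref{sect:notation} fixes the notation. Section~\ref{sect:bottleneck} defines bottleneck problems in general, and describes the incremental solvers on which our algorithms run. The randomized algorithm is in Section~\ref{sect:rand} and the deterministic one is in Section~\ref{sect:det}.

\begin{MainRes}
In the comparison model, bottleneck alternating reachability on a graph with $m$ arcs, $k$ of them weighted, can be solved with zero error in $O(m)$ expected time, and deterministically in $O(m\,\alpha(m,k))$ time.

More generally, let a monotone property of sets of items be maintainable under insertions in total time $M$, where $M$ is at least the number of items. Then its bottleneck can be found with zero error in $O(M)$ expected time.
\end{MainRes}

This is the combination of Proposition~\ref{prop:attr} with Theorems~\ref{thm:rand} and~\ref{thm:det}. The expectation is over the coin flips of the algorithm, and the bound holds for every input. We do not obtain deterministic linear time.

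The following consequences are proved in Section~\ref{sect:apps}.

\begin{Cor}\label{cor:path}
A bottleneck $s$-$t$ path, and a bottleneck spanning arborescence with a given root, of a directed graph can be found in $O(m)$ expected time, and deterministically in $O(m\,\alpha(m))$ time.
\end{Cor}

\begin{Cor}\label{cor:dgg}
In a Deterministic Graphical Game with $k$ terminals, the value of a given vertex and optimal strategies from it can be found in $O(m)$ expected time with $O(k)$ expected comparisons. They can be found deterministically in $O(m\,\alpha(m,k))$ time.
\end{Cor}

\begin{Cor}\label{cor:ug}
The value of a weighted Update Game can be found in $O(m)$ expected time.
\end{Cor}

\subsection{Notation and Preliminaries}\label{sect:notation}
An \emph{alternating graph} $\A=(V,A,\langle V_\square,V_\ocircle\rangle)$ is a finite directed graph with a partition of its vertices between the two players. We write $n=|V|$ and $m=|A|$. We assume that no vertex is isolated, so that $n\le 2m$, and that each vertex of $V_\ocircle$ has an outgoing arc. The arcs of a set $E\subseteq A$ are \emph{weighted}, the others are \emph{free}, and $k=|E|$.

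Given $X\subseteq E$, an arc is \emph{available} if it is free or belongs to $X$. The \emph{attractor} $\Attr_X(T)$ of $T\subseteq V$ is the least set $R\supseteq T$ such that:
\begin{itemize}
\item $u\in V_\square$ is in $R$ if some arc leaving $u$ is available and ends in $R$;
\item $u\in V_\ocircle$ is in $R$ if every arc leaving $u$ is available and ends in $R$.
\end{itemize}
As is standard, these are exactly the vertices from which Player~$\square$ can force a visit to $T$ with only available arcs traversed on the way. He does so by following the arcs that put his vertices into $R$. When all arcs are available, Player~$\ocircle$ can keep any play that starts outside $R$ outside $R$. Both strategies are positional and can be computed in linear time.

Our algorithms run on a RAM with words of logarithmic length and access to fair coin flips. The only operation on weights is a comparison, at unit cost. Ties are broken by index, so the weighted objects are totally ordered.

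We use Ackermann's function as in~\cite{Tar83}: $\Ack(1,j)=2^j$, $\Ack(r,1)=\Ack(r-1,2)$ and $\Ack(r,j)=\Ack(r-1,\Ack(r,j-1))$. For $m\ge k\ge1$ let
\[
\alpha(m,k)=\min\{r\ge1\mid \Ack(r,\lfloor m/k\rfloor)>\log_2 k\},\qquad \alpha(m)=\alpha(m,m).
\]
The function $\alpha(m,k)$ is non-increasing in $m$ and non-decreasing in $k$.

\section{Bottleneck Problems on Alternating Graphs}\label{sect:bottleneck}
Our algorithms use very little about graphs, so we state the problem abstractly.

\begin{Def}\label{def:problem}
A \emph{bottleneck problem} consists of a totally ordered set $E$ of $k$ \emph{items} and a property $P$ of subsets of $E$. The property is monotone, meaning that $P(X)$ and $X\subseteq Y$ imply $P(Y)$. It fails for $\emptyset$ and holds for $E$. The \emph{bottleneck} $e^*$ is the least item $e$ such that $P(\{f\in E\mid f\le e\})$ holds.
\end{Def}

When the order comes from weights, the weight of $e^*$ is the least $\lambda$ such that the items of weight at most $\lambda$ satisfy $P$, however ties were broken.

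\begin{Def}
Let $\A$ be an alternating graph with weighted arcs $E$, and let $S,T\subseteq V$. \emph{Bottleneck alternating reachability} is the bottleneck problem for the property $S\subseteq\Attr_X(T)$.
\end{Def}

In all our applications, the degenerate cases in which $P(\emptyset)$ holds or $P(E)$ fails can be recognized beforehand in linear time.

\begin{Exa}
Let $V_\square=\{s,a,t\}$, $V_\ocircle=\{c\}$, $S=\{s\}$ and $T=\{t\}$. Let the arcs $(s,c)$, $(c,t)$, $(c,a)$, $(a,s)$, $(a,t)$, $(s,t)$ have weights $1,2,3,4,5,6$ respectively. The path $s,c,t$ has bottleneck $2$, but Player~$\ocircle$ may move from $c$ to $a$. With threshold $4$ he can keep the pebble on the cycle $s,c,a$ forever. With threshold $5$ the attractor gains $a$, $c$ and $s$ in this order. So the bottleneck is $(a,t)$.
\end{Exa}

A \emph{block} is a non-empty set of items that are consecutive in the order. It is stored as an unsorted list. To \emph{halve} a block $B$ with $|B|\ge2$ is to split it into its $\lfloor |B|/2\rfloor$ smallest items and the rest. This takes $O(|B|)$ time by linear-time selection~\cite{BFPRT73}. A block $B$ is \emph{next} for $X\subseteq E$ if $X$ is exactly the set of items smaller than all items of $B$.

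\subsection{Incremental and Metered Solvers}
The randomized algorithm accesses $P$ through the following interface.

\begin{Def}\label{def:incremental}
An \emph{incremental solver of cost $M$}, where $M\ge k$, is a deterministic algorithm that holds a set $X$, initially empty, and accepts insertions of items in any order. After its initialization and after each insertion it answers whether $P(X)$ holds. On every sequence of insertions it performs at most $M$ steps in total, up to and including its first answer ``yes''.
\end{Def}

The bound is only amortized: a single insertion may take $\Theta(M)$ steps.

Any such solver can be interrupted and rolled back. Each step overwrites $O(1)$ registers or memory cells. By logging their old contents we can \emph{undo} the last $w$ steps in $O(w)$ time, which restores the earlier state exactly. At any moment, the steps that have not been undone form the beginning of an ordinary execution of the solver. So there are at most $M$ of them.

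The deterministic algorithm needs more. The work must be measured by a function of the inserted set, independent of the order of insertion.

\begin{Def}\label{def:metered}
A \emph{metered solver of cost $M$}, where $M\ge k$, consists of a function and a data structure. The function $W:2^E\to\{0,\dots,M\}\cup\{\infty\}$ is monotone, has $W(\emptyset)=0$, and has $W(X)=\infty$ exactly when $P(X)$ holds. The data structure holds a set $X$ and the number $W(X)$, and is initialized to $X=\emptyset$ in $O(M)$ time. It supports $\Try(B,L)$ for non-empty $B\subseteq E\setminus X$ and integers $L$ with $W(X)\le L\le M$:
\begin{itemize}
\item if $W(X\cup B)\le L$, it adds $B$ to $X$ and returns true, in time $O(|B|+W(X\cup B)-W(X))$;
\item otherwise it leaves $X$ unchanged and returns false, in time $O(|B|+L-W(X))$.
\end{itemize}
In both time bounds, $X$ denotes the set held before the operation.
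\end{Def}

\begin{Prop}\label{prop:attr}
Bottleneck alternating reachability has an incremental solver of cost $O(m)$ and a metered solver of cost $m$.
\end{Prop}
\begin{proof}
We run the usual attractor algorithm. Each vertex $u$ has a counter, initially $1$ if $u\in V_\square$ and the out-degree of $u$ otherwise. Vertices are first \emph{marked} and later \emph{scanned}, and scanning $v$ means going through the arcs that enter $v$. An arc $(u,v)$ \emph{fires} at most once: when $v$ is scanned, if the arc is available then, or when the arc is inserted, if $v$ has already been scanned. Firing decrements the counter of $u$. If the counter becomes $0$ and $u$ is unmarked, then $u$ is marked.

The initialization marks $T$. After it, and after each insertion, we scan marked vertices until none is left unscanned. The marked set is then $\Attr_X(T)$, and a count of the unmarked vertices of $S$ tells whether the property holds. Every vertex is scanned at most once, so the total time is $O(m)$.

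For the metered solver, let $W(X)=\infty$ if $S\subseteq\Attr_X(T)$. Otherwise let $W(X)$ be the sum of the in-degrees of the vertices in $\Attr_X(T)\setminus\Attr_\emptyset(T)$. To perform $\Try(B,L)$, insert the arcs of $B$ and keep a running total. The total starts at $W(X)$ and grows by the in-degree of a vertex at the moment that vertex is marked. As soon as the total exceeds $L$, or all of $S$ is marked, undo the operation and return false. This happens exactly when $W(X\cup B)>L$. The scans go through at most $\min\{L,W(X\cup B)\}-W(X)$ arcs, and all other work takes constant time per inserted or scanned arc.
\end{proof}

\subsection{Applications to Paths, Graphical Games and Update Games}\label{sect:apps}
We now derive the three corollaries from Theorems~\ref{thm:rand} and~\ref{thm:det}.

\begin{proof}[Proof of Corollary~\ref{cor:path}]
Let $V_\ocircle=\emptyset$ and $E=A$. For a path from $s$ to $t$ take $S=\{s\}$ and $T=\{t\}$. For an arborescence directed away from a root, reverse all arcs, let $T$ consist of the root, and take $S=V$. Once the bottleneck is known, one graph search over the arcs up to it gives the path or the arborescence.
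\end{proof}

In a \emph{Deterministic Graphical Game}, each vertex without outgoing arcs is a terminal and carries a real payoff. Every other vertex belongs to Max or to Min. A play that reaches a terminal pays its payoff to Max, and an infinite play pays $0$. Payoffs may be compared with each other and with $0$.

\begin{proof}[Proof of Corollary~\ref{cor:dgg}]
Let $s$ be the start vertex. Compute Max's attractor of the positive terminals and Min's attractor of the negative terminals. If $s$ lies in neither, the value is $0$, and each player secures it by staying out of the other's attractor.

Otherwise assume by symmetry that $s$ lies in Max's attractor. Let Player~$\square$ own Max's vertices and the terminals, and let all arcs of the game be free. Add a vertex $t\in V_\square$ and a weighted arc from each positive terminal to $t$, where a larger payoff makes a lighter arc. The bottleneck for $S=\{s\}$ and $T=\{t\}$ gives the largest payoff $\lambda>0$ such that Max can force a terminal of payoff at least $\lambda$. His attractor strategy secures $\lambda$. By maximality, $s$ is outside Max's attractor of the terminals of payoff greater than $\lambda$. By staying outside it, Min concedes at most $\lambda$. So $\lambda$ is the value and both strategies are optimal. The instance has at most $m+k\le 2m$ arcs, and at most $k$ of them are weighted.
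\end{proof}

A \emph{weighted Update Game} is played on an alternating graph with $n\ge2$ in which all arcs are weighted. Its value is the least weight $\lambda$ such that Player~$\square$ can ensure, from every start vertex, that all vertices are visited infinitely often and no arc heavier than $\lambda$ is traversed. The value is $\infty$ if there is no such $\lambda$. We need an incremental form of the linear-time algorithm of~\cite{CR16}, which is given in Appendix~\ref{app:ug}.

\begin{Prop}\label{prop:ug}
Let $E$ be the set of arcs leaving $V_\square$, and let all other arcs be free. The property that $\Attr_X(\{v\})=V$ for every $v\in V$ has an incremental solver of cost $O(m)$.
\end{Prop}

\begin{proof}[Proof of Corollary~\ref{cor:ug}]
Player~$\square$ can achieve $\lambda$ if and only if every vertex has attractor $V$ when the available arcs are those of weight at most $\lambda$. Necessity is immediate. For sufficiency, he visits the vertices in a fixed cyclic order by playing their attractor strategies in turn. Since $n\ge2$, the condition requires every arc leaving $V_\ocircle$ to be available. So the value is the larger of two weights: that of the heaviest arc leaving $V_\ocircle$, and that of the bottleneck for the property in Proposition~\ref{prop:ug}. If this property holds for $\emptyset$, only the first weight counts. If it fails for $E$, the value is $\infty$.
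\end{proof}

\section{Expected Linear-Time Algorithm}\label{sect:rand}

\subsection{Classical Threshold Search}
We recall the method of Gabow and Tarjan~\cite{GT88}. Suppose that $e^*$ is known to lie in a block of $k/q$ items. In $O(k)$ time this block can be split into $2^q$ blocks of nearly equal size. One run of an incremental solver, which inserts these blocks in order, finds the one containing $e^*$. After $O(\log^* k)$ runs a single item remains.

Each run overshoots. It inserts a block containing $e^*$ together with heavier items, and this may take $\Theta(M)$ steps that must then be discarded. To reach linear time, we have to give up on such a block early, without knowing that it contains $e^*$.

\subsection{Key Ideas}
We give the insertion of each block $B$ a budget of steps. If the budget runs out, or the solver answers ``yes'', we undo the insertion and treat the two halves of $B$ in turn. The two obvious budgets both fail. With an unlimited budget, each of the $\log k$ blocks containing $e^*$ may waste $\Theta(M)$ steps. With budget $c|B|$ for a constant $c$, a solver that takes $c+1$ steps per item forces us to sort all the items. We use a random budget with a heavy tail.

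\begin{center}
\fbox{\parbox{0.9\textwidth}{\textbf{Budget Rule.} Start with a budget of $|B|$ steps. Whenever the budget is exhausted, flip a fair coin. On heads, multiply the budget by four and continue. On tails, give up.}}
\end{center}

An insertion survives for $w\ge|B|$ steps with probability about $\sqrt{|B|/w}$. This has two effects. If $e^*\notin B$, the insertion is completed often enough that its expected useful work pays for its expected waste, and the useful work of the whole algorithm is at most $M$. If $e^*\in B$, all the work is wasted, but its expectation is only $O(\sqrt{|B|M})$. This quantity decreases geometrically as the block is halved.

\subsection{Description and Analysis}
We initialize the solver and call $\Visit(E)$ (Algorithm~\ref{algo:visit}).

\begin{algorithm}[h]
\caption{Randomized bottleneck search}\label{algo:visit}
\Fn{$\Visit(B)$}{
  \If{$|B|=1$}{
    insert the item of $B$\;
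    \lIf{the solver answers ``yes''}{output this item and halt}
    \Return\;
  }
  $\textit{budget}\leftarrow|B|$\;\label{l:budget}
  \Repeat{the solver has answered ``yes'', or a fresh coin flip shows tails}{
    continue inserting the items of $B$ in list order, until all are inserted, or the solver answers ``yes'', or it has performed $\textit{budget}$ steps since line~\ref{l:budget}\;
    \lIf{all of $B$ is inserted and the answer is ``no''}{\Return}
    $\textit{budget}\leftarrow4\cdot\textit{budget}$\;
  }
  undo the steps performed since line~\ref{l:budget}\;\label{l:undo}
  halve $B$ into a lower half $B'$ and an upper half $B''$\;
  $\Visit(B')$; $\Visit(B'')$\;
}
\end{algorithm}

We call lines~\ref{l:budget}--\ref{l:undo} the \emph{attempt} on $B$. The attempt \emph{fails} if it reaches line~\ref{l:undo}. The solver steps of a failed attempt are \emph{lost}, and all other solver steps are \emph{kept}. A block is \emph{critical} if it contains $e^*$.

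\begin{Lem}\label{lem:correct}
Suppose that $\Visit(B)$ is called when $B$ is next for $X$ and $e^*\notin X$. If $B$ is critical, the call outputs $e^*$. Otherwise it returns after adding exactly $B$ to $X$. All its recursive calls satisfy the same hypothesis.
\end{Lem}
\begin{proof}
The set $X\cup B$ is an initial segment of the order, so $P(X\cup B)$ holds if and only if $B$ is critical. This settles the case $|B|=1$. It also shows that an attempt on a critical block always fails. An attempt that does not fail adds exactly $B$ to $X$. A failed attempt restores $X$, and the claim follows by induction, applied first to $B'$ and then, if that call returns, to $B''$.
\end{proof}

Hence $\Visit(E)$ always outputs $e^*$. We analyze an attempt for a general initial budget, as this will also give the bound on comparisons.

\begin{Lem}\label{lem:attempt}
Consider an attempt on $B$ whose initial budget is an integer $b$ with $1\le b\le M$. Condition on everything that happened before the attempt.
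\begin{enumerate}
\item If $B$ is not critical, the expected number of lost steps of the attempt is at most twice the expected number of its kept steps.
\item If $B$ is critical, the expected number of lost steps is at most $2\sqrt{bM}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Imagine that the coins of the attempt are flipped in advance, and let $G$ be the number of heads before the first tails. The attempt is allowed $4^Gb$ steps, and $\Pr[G=j]=2^{-j-1}$. For every integer $g\ge0$ we have
\begin{equation}\label{eq:geom}
\Pr[G\ge g]=2^{-g}\qquad\text{and}\qquad\sum_{j<g}\Pr[G=j]\cdot4^jb<2^{g-1}b.
\end{equation}

\emph{Proof of (1).} Let $w$ be the number of steps that the solver would take to insert all of $B$. This number is determined by the past, and the solver would not answer ``yes''. Let $g\ge0$ be least with $4^gb\ge w$. The attempt fails exactly when $G<g$, and then it loses $4^Gb$ steps. If $g=0$, nothing is lost. Otherwise $w>4^{g-1}b$, and \eqref{eq:geom} gives
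\[
\Ex[\text{lost}]<2^{g-1}b=2\cdot2^{-g}\cdot4^{g-1}b<2\cdot2^{-g}w=2\,\Ex[\text{kept}].
\]

\emph{Proof of (2).} The attempt takes at most $\min\{M,4^Gb\}$ steps. Let $g\ge0$ be least with $4^gb\ge M$, so that $2^{g-1}\le\sqrt{M/b}\le2^g$. By \eqref{eq:geom},
\[
\Ex[\text{lost}]\le2^{g-1}b+2^{-g}M\le2\sqrt{bM}.\qedhere
\]
\end{proof}

\begin{Thm}\label{thm:rand}
If a bottleneck problem on $k$ items has an incremental solver of cost $M$, then its bottleneck can be found with zero error in $O(M)$ expected time. If $M$ is known, this can be done with $O(k)$ expected comparisons.
\end{Thm}
\begin{proof}
The blocks that can be visited form a fixed finite binary tree, obtained by halving $E$ repeatedly. A block of depth $i$ has at most $\lceil k/2^i\rceil$ items. If it has at least two, then $i<\log_2k$ and it has at most $2k/2^i$. There is at most one critical block of each depth.

In every execution at most $M$ steps are kept. Take expectations in Lemma~\ref{lem:attempt}(1) and sum over the non-critical blocks of the tree, counting zero for a block on which no attempt is made. This gives
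\begin{equation}\label{eq:lost}
\Ex[\text{steps lost on non-critical blocks}]\le2M.
\end{equation}
By Lemma~\ref{lem:attempt}(2), the expected number of steps lost on critical blocks is at most
\[
\sum_{i\ge0}2\sqrt{2kM/2^i}\le10\sqrt{kM}\le10M.
\]
Logging, undoing, counting steps and flipping coins take constant time per solver step. There are fewer than $2k$ calls of $\Visit$.

It remains to pay for halving. A non-critical block $B$ is halved only after an attempt that lost at least $|B|$ steps. By \eqref{eq:lost}, these blocks take $O(M)$ expected time to halve. The sizes of the critical blocks that are halved sum to $O(k)$. This proves the first claim.

For the second claim, replace the initial budget of a block of depth $i$ by $b_i$, where $b_0=M$ and $b_{i+1}=\lceil2b_i/3\rceil$. By induction,
\[
\lceil k/2^i\rceil\le b_i\le M\qquad\text{and}\qquad(2/3)^iM\le b_i\le(2/3)^iM+2.
\]
Inequality \eqref{eq:lost} still holds. The critical blocks lose at most $\sum_{i<\log_2k}2\sqrt{b_iM}=O(M)$ steps in expectation, so the time bound is unchanged. A failed attempt on a non-critical block of depth $i$ now loses at least $b_i$ steps. By \eqref{eq:lost}, the expected number of blocks halved at depth $i$ is therefore at most $1+2(3/2)^i$. Halving one of them takes $O(k/2^i)$ comparisons, and no other comparisons are made. The sum over $i$ is $O(k)$.
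\end{proof}

\section{Deterministic Inverse-Ackermann Algorithm}\label{sect:det}

\subsection{Key Ideas}
Without coins, the input can place the bottleneck wherever the budget is large. A metered solver offers a different way to pay for waste. If a block $B$ is too expensive for its budget and $e^*\notin B$, then $W$ must grow by more than that budget while $B$ is inserted, in whatever pieces this is done. Nested blocks would charge the same growth several times. We therefore double the budget at each level of nesting, so that these charges form a geometric sum.

Doubling can only go on for a few levels, so each level has to shrink the block a great deal. Finding the place in a block where a budget is exceeded is again a bottleneck problem, and we solve it approximately by recursion. Each level of recursion iterates the shrinking function of the level below it, and adds $O(M)$ to the running time.

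\subsection{Description and Analysis}
Fix a metered solver of cost $M$, and let $N$ be the least power of two with $N\ge4M$. For $d\ge1$ define
\[
F_0(d)=2d,\qquad F_r(d)=F_{r-1}^{(d)}(2d)\quad(r\ge1),
\]
where $F^{(d)}$ denotes the $d$-fold iterate. Each $F_r$ is increasing and satisfies $F_r(d)\ge2d$. We have $F_1(d)=2^{d+1}d$. For $r\ge2$, the number $\Ack(r,d)$ is the $d$-fold iterate of $\Ack(r-1,\cdot)$ at $2$. By induction, $F_r(d)\ge\Ack(r,d)$ for all $r\ge1$.

The procedure $\Locate_r(B,d,L)$ of Algorithm~\ref{algo:locate} inserts an initial part of $B$ and returns a small block in which $W$ passes the limit $L$. Its subprocedure $\Sweep$ uses the values $r,d,L,b$ of the call of $\Locate$ to which it belongs. A call $\Locate_r(B,d,L)$ is \emph{legal} if
\[
d\ge1,\quad B\text{ is next for }X,\quad2\le|B|\le N/4^d,\quad W(X)\le L\le M,\quad W(X\cup B)>L.
\]

\begin{algorithm}[h]
\caption{Deterministic bottleneck search}\label{algo:locate}
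\Fn{$\Locate_r(B,d,L)$}{
  $b\leftarrow N/4^d$\;
  halve $B$ recursively to depth $2d$, leaving singletons alone, into blocks $B_1<\dots<B_q$\;\label{l:split}
  \lFor{$j=1,\dots,q$}{$\Sweep(B_j,2d,0)$}
}
\Fn{$\Sweep(C,\delta,i)$}{
  \While{$C\neq\emptyset$}{
    \If{$r=0$ or $i=d$ or $|C|=1$}{
      \lIf{$\Try(C,L)$}{\Return}
      end the current call of $\Locate_r$ with result $(C,\delta)$\;\label{l:exit}
    }
    $L'\leftarrow\min\{L,\;W(X)+2^ib\}$\;
    \lIf{$\Try(C,L')$}{\Return}
    $(C',\delta')\leftarrow\Locate_{r-1}(C,\delta,L')$\;\label{l:rec}
    $\Sweep(C',\delta',i+1)$\;\label{l:child}
    $C\leftarrow C\setminus X$\;\label{l:filter}
  }
}
\end{algorithm}

\begin{Lem}\label{lem:locate}
A legal call $\Locate_r(B,d,L)$ makes only legal calls and ends with a result $(C,\delta)$. At that time $C\subseteq B$ is next for $X$, and $W(X)\le L<W(X\cup C)$. Moreover, either $|C|=1$, or $\delta=F_r(d)$ and $|C|\le N/4^\delta$.
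\end{Lem}
\begin{proof}
We use induction on $r$. Let $\delta_0=2d$ and, if $r\ge1$, let $\delta_{i+1}=F_{r-1}(\delta_i)$. Every limit used during the call is at most $L$, so $W(X)\le L$ throughout. We claim that at the start of each iteration of the loop in $\Sweep(C,\delta,i)$:
\begin{quote}
$C\subseteq B$ is next for $X$, and if $|C|\ge2$ then $\delta=\delta_i$ and $|C|\le N/4^{\delta}$.
\end{quote}
We also claim that a call of $\Sweep$ that returns has added exactly its block to $X$. Both claims are checked along the execution.

The blocks $B_j$ have at most $\lceil b/4^d\rceil$ items. As $b$ is a power of two, each is a singleton or has at most $N/4^{2d}$ items. Each is next for $X$ when its turn comes. If line~\ref{l:rec} is reached, then $|C|\ge2$ and $\Try(C,L')$ has just failed, so the call made there is legal. By induction on $r$, its result $(C',\delta')$ satisfies the first claim for $i+1$. If line~\ref{l:child} returns, a non-empty initial part of $C$ has been inserted. Line~\ref{l:filter} then leaves either the empty set or a smaller block that is next for $X$. Finally, $\Sweep$ returns only when its remaining block is empty or has just been inserted. This proves both claims, and also termination, since $i\le d$.

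The calls $\Sweep(B_j,2d,0)$ cannot all return, since inserting all of $B$ would raise $W$ above $L$. So line~\ref{l:exit} is reached, just after $\Try(C,L)$ has failed. If $|C|\ge2$ at that point, then either $r=0$ and $\delta=\delta_0=F_0(d)$, or $i=d$ and $\delta=\delta_d=F_r(d)$.
\end{proof}

To measure time, we \emph{charge} each $\Try$ the quantity inside its $O(\cdot)$ bound in Definition~\ref{def:metered}. We charge $2d|B|$ for line~\ref{l:split}, and $|C|$ for line~\ref{l:filter}, which is implemented by flagging the items of $X$. The running time is at most a constant times the total charge.

\begin{Lem}\label{lem:charge}
Suppose that a legal call $\Locate_r(B,d,L)$ raises $W(X)$ by $\Delta$, to a final value $W_{\mathrm{end}}$. Its total charge, including nested calls, is at most
\[
(1+38r)\,\Delta+(L-W_{\mathrm{end}})+14N/2^d.
\]
\end{Lem}
\begin{proof}
We use induction on $r$. Note that $N/2^d=2^db$, and that every block involved has at most $b$ items.

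Consider the calls of $\Sweep$ that belong to this call of $\Locate_r$. A \emph{round} is an iteration of their loop that reaches line~\ref{l:rec}, and its \emph{budget} is $a=2^ib$. The \emph{children} of a round are the rounds of the loop that it starts at line~\ref{l:child}. They have budget $2a$.

Each call of $\Sweep$ has at most one iteration that is not a round, namely its last one. Such an iteration consists of a single $\Try$. We assign the term $|C|$ in the charge of this $\Try$ to the round that made the call. For the calls $\Sweep(B_j,2d,0)$ there is no such round, and these terms sum to at most $b$. The other term in the charge is the growth of $W$ if the $\Try$ succeeds. It is $L-W_{\mathrm{end}}$ for the single one that fails. For $r=0$ there are no rounds, so the total charge is at most $\Delta+(L-W_{\mathrm{end}})+(2d+1)b$, and the claim holds.

Let $r\ge1$. A round of budget $a$ is charged as follows, apart from its descendants:
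\begin{itemize}
\item at most $2a$ for its failed $\Try$;
\item at most $a$ for line~\ref{l:filter}, and at most $a$ for the term assigned to it above;
\item at most $(1+38(r-1))\Delta'+a+14b$ for line~\ref{l:rec}, where $\Delta'$ is the growth of $W$ during that line.
\end{itemize}
The last bound is the induction hypothesis, with $L'-W(X)\le a$ and $N/2^\delta\le N/2^{2d}=b$. Each unit of growth of $W$ occurs either in one execution of line~\ref{l:rec} or in one successful $\Try$ outside it. So the total charge is at most
\begin{equation}\label{eq:total}
(1+38(r-1))\Delta+(L-W_{\mathrm{end}})+(2d+1)b+\sum_{\text{rounds}}(5a+14b).
\end{equation}

Call a round \emph{finished} if it reaches line~\ref{l:filter}. At the end of a finished round, $C'$ has been inserted, so $L'<W(X)\le L$. Hence $L'\ne L$, which means that $L'$ exceeds the value of $W$ at the start of the round by exactly $a$. So $W$ grows by more than $a$ during the round.

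The finished rounds without children occupy disjoint periods of time, so their budgets sum to at most $\Delta$. Every other finished round is an ancestor of one of them, and budgets halve from child to parent. The budgets of all finished rounds therefore sum to at most $2\Delta$. Since $b\le a$, these rounds contribute at most $19\cdot2\Delta=38\Delta$ to the sum in \eqref{eq:total}.

The unfinished rounds are those in progress when line~\ref{l:exit} is reached. There is at most one for each $i\in\{0,\dots,d-1\}$, so they contribute at most $(5\cdot2^d+14d)b$. Finally, $2d+1\le2\cdot2^d$ and $14d\le7\cdot2^d$, so
\[
(2d+1)b+(5\cdot2^d+14d)b\le14\cdot2^db=14N/2^d.\qedhere
\]
\end{proof}

\begin{Thm}\label{thm:det}
If a bottleneck problem on $k$ items has a metered solver of cost $M$, then its bottleneck can be found deterministically in $O(M\,\alpha(M,k))$ time.
\end{Thm}
\begin{proof}
Let $d_0=\lfloor\log_4(N/k)\rfloor\ge1$, and start with $(B,d)=(E,d_0)$. Perform
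\[
(B,d)\leftarrow\Locate_r(B,d,M)
\]
three times, with $r=1$, $r=1$ and $r=\alpha(M,k)$, stopping as soon as $|B|=1$. By Lemma~\ref{lem:locate}, each call is legal, $B$ remains next for $X$, and $W(X)\le M<W(X\cup B)$. Thus $P(X)$ fails and $P(X\cup B)$ holds, so $e^*\in B$. By Lemma~\ref{lem:charge}, the three calls take $O(M\,\alpha(M,k))$ time.

Suppose that $|B|\ge2$ after the third call, and let $d_1,d_2,d_3$ be the values of $d$ that were returned. Then $d_1=F_1(d_0)\ge2d_0+2$, so
\[
d_2=F_1(d_1)\ge4^{d_0+1}>N/k\ge M/k.
\]
Consequently $d_3\ge\Ack(\alpha(M,k),\lfloor M/k\rfloor)>\log_2k$. We also have $d_3\ge2d_2$. Averaging the two bounds gives $d_3\ge d_2+\log_4k$, and so $4^{d_3}\ge4^{d_2}k>N$. This contradicts $|B|\le N/4^{d_3}$. Hence the algorithm ends with $B=\{e^*\}$.
\end{proof}

\section{Related and Future Works}
Our algorithms share with~\cite{GT88,AHMS12,CKTZZ16} the idea of splitting the weights by selection and inserting the resulting blocks into an incremental search. The new ingredients are the interruption of an insertion, the choice of its budget, and the way its waste is paid for. Schedules of geometrically growing cutoffs are familiar from the restart strategies of Luby, Sinclair and Zuckerman~\cite{LSZ93}, where they speed up Las Vegas algorithms with unknown running-time distributions.

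For integer weights that fit in a machine word, linear time for bottleneck paths and arborescences was already known on the word RAM~\cite{CKTZZ16}. That result operates on the bits of the weights, so it does not apply in the comparison model.

The status of directed bottleneck paths now resembles that of minimum spanning trees, which have an expected linear-time algorithm~\cite{KKT95} and a deterministic inverse-Ackermann one~\cite{Cha00}. We leave open whether deterministic linear time is possible. We also do not know whether the bound of Theorem~\ref{thm:rand} can be made to hold with high probability.

Our algorithms find a single threshold. Computing the values of all start vertices at once is a different problem. For one player, Duan, Lyu, Wu and Xie~\cite{DLWX18} solve it in randomized $O(m\sqrt{\log n})$ time, and our method does not improve on this.

\section{Conclusion}
A monotone property that can be maintained under insertions in linear total time has a bottleneck version that can be solved in expected linear time, using only comparisons on the weights. Thus bottleneck weights add only a constant factor to the expected cost of directed reachability, alternating reachability and Update Games.

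\appendix
\section{Proof that Update Games Have a Linear-Time Incremental Solver}\label{app:ug}
The solver is a path-based~\cite{Gab00} form of the searches of Comin and Rizzi~\cite{CR16} and of Allamigeon~\cite{All14}. Where those searches would output their first component, it pauses and waits for another arc.

We use the following special case of the theorem of Gabow and Tarjan~\cite{GT85}. Start from the partition of $\{1,\dots,n\}$ into singletons. Any on-line sequence of $q$ operations, each of which merges two adjacent intervals or finds the interval containing a given number, can be performed deterministically in $O(n+q)$ total time on a RAM.

\begin{proof}[Proof of Proposition~\ref{prop:ug}]
We describe attractors by \emph{rules}, each with a non-empty \emph{body} and a \emph{head}. An inserted arc $(u,v)$ gives a rule with body $\{v\}$ and head $u$. A vertex $u\in V_\ocircle$ gives a rule with head $u$ whose body is the set of out-neighbours of $u$. A set is \emph{closed} if it contains the head of every rule whose body it contains. Then $\cl(v)=\Attr_X(\{v\})$ is the least closed set containing $v$.

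\emph{The state.} The solver numbers vertices in the order in which it visits them. The visited vertices are partitioned into intervals $Q_1,\dots,Q_t$ of this numbering, listed in increasing order. A rule is \emph{ready} if its whole body has been visited, and then its \emph{anchor} is the first visited vertex of its body. Each interval has a list of rules. When a rule becomes ready, or is inserted already ready, it is appended to the list of the interval containing its anchor. Initially one arbitrary vertex is visited, and it forms $Q_1$.

\emph{The steps.} After the initialization and after each insertion, the solver repeats the following while the list of $Q_t$ is non-empty. It removes a rule from that list, say with head $u$.
\begin{itemize}
\item If $u$ is unvisited, it visits $u$ and makes $\{u\}$ the new last interval.
\item If $u\in Q_i$, it merges $Q_i,\dots,Q_t$ and concatenates their lists.
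\end{itemize}
When the list of $Q_t$ is empty, it answers ``yes'' if $Q_t=V$ and ``no'' otherwise.

\emph{Correctness.} Two invariants hold.
\begin{enumerate}
\item[(I1)] If $v\in Q_i$, then $\cl(v)\supseteq Q_i\cup\dots\cup Q_t$.
\item[(I2)] Each ready rule is in the list of the interval containing its anchor, or else its head lies in that interval or in a later one.
\end{enumerate}
They hold initially, and insertions preserve them. Consider the removal of a rule with head $u$. Its anchor lies in $Q_t$, so its whole body does. By (I1), $u\in\cl(v)$ for every visited $v$. This preserves (I1) when $u$ is new. When $u\in Q_i$, every $v$ in the merged interval has $\cl(v)\supseteq\cl(u)\supseteq Q_i\cup\dots\cup Q_t$, so (I1) is again preserved. In both cases the removed rule satisfies the second alternative of (I2). Merging intervals preserves (I2) for all other rules.

Now suppose that the list of $Q_t$ is empty. If $Q_t=V$, then (I1) gives $\cl(v)=V$ for every $v$. Otherwise (I2) shows that $Q_t$ is closed, so $\cl(v)\subseteq Q_t\neq V$ for $v\in Q_t$. The answer is correct in both cases.

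\emph{Running time.} Each vertex keeps the rules whose body contains it. Each rule keeps the number of unvisited vertices in its body, and the first visited one. Detecting the ready rules and their anchors thus takes $O(m)$ time in total. Each rule causes at most one find, and enters and leaves a list at most once. There are fewer than $n$ merges of adjacent intervals, each with a constant-time concatenation. By~\cite{GT85}, the total time on any sequence of insertions is $O(m)$.
\end{proof}

\end{document}
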